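\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bU}{\mathbf{U}}

\begin{document}

\title{Dimension of self-conformal measures without exponential separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a holomorphic IFS in the plane which preserves no point and no real-analytic curve, and which is not conjugate to a homothetic IFS. Feng and Rapaport computed the dimension of its self-conformal measures under exponential separation. We show that no separation is needed when the maps are algebraic functions, such as polynomials or rational maps with arbitrary complex coefficients: the dimension equals $\min\{2,h/\chi\}$, where $h$ is the random walk entropy and $\chi$ is the Lyapunov exponent. For arbitrary holomorphic maps we prove the same formula under doubly exponential separation. Exact overlaps are allowed in both cases, and both results have counterparts on the real line. This extends the recent solution of the exact overlaps conjecture from similarities to nonlinear algebraic maps.
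\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $\Phi=\{\varphi_i\}_{i\in\Lambda}$ be a finite conformal iterated function system (IFS) in $\R^d$, with attractor $K_\Phi$. A positive probability vector $p=(p_i)_{i\in\Lambda}$ determines a self-conformal measure, namely the probability measure solving $\mu=\sum_i p_i\cdot\varphi_i\mu$. Feng and Hu \cite{FH} proved that $\mu$ is exact dimensional, and we are concerned with the value of $\dim\mu$.

For $u=i_1\ldots i_n\in\Lambda^n$ put $\varphi_u:=\varphi_{i_1}\circ\cdots\circ\varphi_{i_n}$ and $p_u:=p_{i_1}\cdots p_{i_n}$, and let $\nu_n:=\sum_{u\in\Lambda^n}p_u\delta_{\varphi_u}$. The random walk entropy and the Lyapunov exponent are
\[
h:=\lim_{n\to\infty}\frac1nH(\nu_n)=\inf_{n\ge1}\frac1nH(\nu_n)
\quad\text{and}\quad
\chi:=-\sum_{i\in\Lambda}p_i\int\log|\varphi_i'|\,d\mu,
\]
where $H$ is Shannon entropy and logarithms are in base $2$. One says that $\Phi$ has exact overlaps if $\varphi_u=\varphi_v$ for two different words of equal length. If it has none, then $h=H(p)$. Unless there is a geometric obstruction, the expected formula is
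\begin{equation}\label{eq:expected}
\dim\mu=\min\{d,h/\chi\}.
\end{equation}
For similarities of $\R$ without exact overlaps, this is the exact overlaps conjecture.

The system is called exponentially separated if, for some $c>0$ and infinitely many $n$, different words of length $n$ give maps at uniform distance at least $c^n$. Under this condition, Hochman proved \eqref{eq:expected} for self-similar measures on $\R$ \cite{Ho1} and, with irreducibility assumptions, on $\R^d$ \cite{Ho2}. M\"obius maps were treated by Hochman and Solomyak \cite{HS} and by Rapaport and Ren \cite{RR}, real-analytic maps of an interval by Rapaport \cite{Ra1}, and holomorphic maps by Feng and Rapaport \cite{FR}. Sufficient conditions for exponential separation, and its genericity, were obtained by B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT} and by K\"aenm\"aki \cite{Ka}. However, the condition may fail in the absence of exact overlaps \cite{Ba,BK}. As noted in \cite{Ra1}, it is not clear that it follows from their absence even for polynomials with algebraic coefficients.

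Very recently, OpenAI \cite{OAI} and Kittle and Kogler \cite{KK} proved \eqref{eq:expected} for all self-similar measures on $\R$. An extension to similarities whose rotations generate a virtually solvable group, which covers the plane, is reported in \cite{KK}, and diagonal self-affine systems are treated in \cite{Ra2}. The proofs in \cite{OAI,KK} use the fact that the translation part of a long composition is, after conditioning on little information, a sum of digits, so that its range has small sumsets. Compositions of nonlinear maps have no such structure.

In this paper we give a different argument, which relies on nonlinearity. It removes the separation hypothesis from the theorems of \cite{FR} and \cite{Ra1} for all algebraic maps, and weakens it by a full exponential for all other maps.

\subsection{Setup and the main result}

We adopt the setting of \cite{FR}. A holomorphic IFS on a bounded domain $\Omega\subset\C$ is a finite family $\Phi=\{\varphi_i\}_{i\in\Lambda}$ of maps, holomorphic and injective on a domain containing $\overline\Omega$, with $\varphi_i(\overline\Omega)\subset\Omega$ and $0<|\varphi_i'|<1$ on $\overline\Omega$. A regular real-analytic curve is an embedded one-dimensional real-analytic submanifold of $\C$, possibly disconnected. We call $\Phi$ \emph{linearizable} if there is a holomorphic injection $\psi:\Omega\to\C$ for which every $\psi\circ\varphi_i\circ\psi^{-1}$ has the form $z\mapsto a_iz+b_i$. If this can be done with all $a_i$ real, then $\Phi$ is holomorphically conjugate to a homothetic IFS. We write $\|f\|_E:=\sup_E|f|$.

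\begin{defn}\label{def:tame}
A holomorphic IFS $\Phi$ on $\Omega$ is called
\begin{enumerate}
\item \emph{algebraic} if for each $i\in\Lambda$ there is a nonzero $P_i\in\C[X,Y]$ with $P_i(z,\varphi_i(z))=0$ on $\Omega$;
\item \emph{doubly exponentially separated} if there is $C>1$ such that, for infinitely many $n$, all $u,v\in\Lambda^n$ satisfy
\[
\varphi_u=\varphi_v\quad\text{or}\quad\|\varphi_u-\varphi_v\|_\Omega\ge2^{-C^n};
\]
\item \emph{tame} if there are $C>1$ and a nonempty compact set $E\subset\Omega$ such that, for infinitely many $n$, all $u,v\in\Lambda^n$ satisfy
\begin{equation}\label{eq:tame}
\|\varphi_u-\varphi_v\|_\Omega\le2^{C^n}\|\varphi_u-\varphi_v\|_E.
\end{equation}
\end{enumerate}
\end{defn}

Polynomials, rational maps and their inverse branches are algebraic, whatever their coefficients. Tameness does not bound the distance between compositions from below. It only compares two norms of their difference.

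\begin{prop}\label{prop:tame}
A holomorphic IFS which is algebraic or doubly exponentially separated is tame.
\end{prop}

\begin{thm}\label{thm:main}
Let $\Phi$ be a holomorphic IFS on a bounded domain $\Omega\subset\C$, and assume the following.
\begin{enumerate}[label=\textup{(M\arabic*)}]
\item\label{M1} No point is fixed by all the maps in $\Phi$.
\item\label{M2} No nonempty regular real-analytic curve $\Gamma\subset\Omega$, closed in $\Omega$, satisfies $\varphi_i(\Gamma)\subset\Gamma$ for all $i\in\Lambda$.
\item\label{M3} No homothetic IFS is holomorphically conjugate to $\Phi$.
\item\label{M4} $\Phi$ is algebraic, or doubly exponentially separated, or more generally tame.
\end{enumerate}
Then the self-conformal measure of each positive probability vector $p$ satisfies
\[
\dim\mu=\min\{2,h/\chi\}.
\]
In particular, $\dim\mu=\min\{2,H(p)/\chi\}$ if there are no exact overlaps.
\end{thm}

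Conditions \ref{M1}--\ref{M3} are those of \cite[Theorem 1.5]{FR}, and the need for them is discussed there. An exponentially separated system is tame and has no exact overlaps, so that theorem is a special case of Theorem \ref{thm:main}. For algebraic systems nothing is assumed in place of separation. For transcendental maps we do not know whether \ref{M4} can be omitted.

Conditions \ref{M2} and \ref{M3} play no role below dimension one.

\begin{thm}\label{thm:low}
If $\Phi$ is a tame holomorphic IFS satisfying \ref{M1}, then for each positive probability vector $p$,
\[
\min\{1,h/\chi\}\le\dim\mu\le\min\{2,h/\chi\}.
\]
Thus $\dim\mu=\min\{1,h/\chi\}$ when $h\le\chi$, and also when $K_\Phi$ lies on a regular real-analytic curve.
\end{thm}

By an analytic IFS on a compact interval $I$ we mean a finite family of real-analytic maps $\varphi_i:I\to I$ with $0<|\varphi_i'|<1$. It extends to a holomorphic IFS on the $\epsilon$-neighborhood of $I$ in $\C$ for small $\epsilon$. Proposition \ref{prop:tame} and Theorem \ref{thm:low} therefore give the following strengthening of the main theorem of \cite{Ra1}.

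\begin{cor}\label{cor:line}
Let $\Phi$ be an analytic IFS on $I$ without a common fixed point. If $\Phi$ is algebraic, or doubly exponentially separated with respect to $\|\cdot\|_I$, then $\dim\mu=\min\{1,h/\chi\}$ for each positive probability vector $p$.
\end{cor}

\subsection{Dimension of self-conformal sets}

Let $s(\Phi)$ be the zero of the pressure function $t\mapsto\lim_n\frac1n\log\sum_{u\in\Lambda^n}\|\varphi_u'\|_\Omega^t$. The natural covers of the attractor show that $\dim_HK_\Phi\le s(\Phi)$.

\begin{cor}\label{cor:sets}
Suppose that $\Phi$ has no exact overlaps. Then $\dim_HK_\Phi=\min\{2,s(\Phi)\}$ under the hypotheses of Theorem \ref{thm:main}, and $\dim_HK_\Phi=\min\{1,s(\Phi)\}$ under those of Corollary \ref{cor:line}.
\end{cor}

\subsection{Translates of a polynomial}

Say that $\Phi$ has a non-real multiplier if the derivative of some $\varphi_u$ at its fixed point is not real. This implies \ref{M2} and \ref{M3}; see the proof of \cite[Corollary 1.7]{FR}. In the next family the translations are subject to no separation or arithmetic condition.

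\begin{cor}
Let $P$ be a polynomial of degree $d\ge2$, let $|\Lambda|\ge2$, and let $\varphi_i=P+b_i$ with distinct constants $b_i$.
\begin{enumerate}
\item If $\Phi$ is an analytic IFS on an interval, then $\dim_HK_\Phi=\min\{1,s(\Phi)\}$, and $\dim\mu=\min\{1,H(p)/\chi\}$ for every positive $p$.
\item If $\Phi$ is a holomorphic IFS with a non-real multiplier, then the same formulas hold with $2$ in place of $1$.
\end{enumerate}
\end{cor}

\begin{proof}
The system is algebraic and has no common fixed point, so it suffices to exclude exact overlaps. By induction, for $n\ge1$ and $u\in\Lambda^n$ the difference between $\varphi_u$ and the $n$th iterate of $P$ has degree at most $d^n-d$. Hence the two leading coefficients of $\varphi_u$ depend only on $n$. If $\varphi_{ui}=\varphi_{vj}$ with $u,v\in\Lambda^n$, then $\varphi_u(x+b_i)=\varphi_v(x+b_j)$ identically. Comparing the coefficients of $x^{d^n-1}$ gives $b_i=b_j$. Thus $i=j$ and $\varphi_u=\varphi_v$, and we conclude by induction.
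\end{proof}

\subsection{One-parameter families of algebraic IFSs}

In \cite[Corollary 1.8]{FR} the exceptional parameters form a set of Hausdorff dimension zero. For algebraic maps we obtain a countable set.

\begin{cor}
Let $J\subset\R$ be a compact interval, and let $\Phi_t=\{\varphi_{i,t}\}_{i\in\Lambda}$, $t\in J$, be algebraic holomorphic IFSs on $\Omega$, with $\varphi_{i,t}(z)$ real-analytic in $(t,z)$ near $J\times\overline\Omega$. Suppose that each of the following holds for at least one parameter: there is no common fixed point; there are no exact overlaps; there is a non-real multiplier. Then, for all $t$ outside a countable set, $\Phi_t$ satisfies $\dim_HK_{\Phi_t}=\min\{2,s(\Phi_t)\}$ and $\dim\mu=\min\{2,H(p)/\chi\}$ for every positive $p$.
\end{cor}

\begin{proof}
Fixed points and multipliers are real-analytic in $t$ by the implicit function theorem, so the first and third properties fail for finitely many $t$. Each identity $\varphi_{u,t}=\varphi_{v,t}$, with $u\ne v$ of equal length, also holds for finitely many $t$. Now apply Theorem \ref{thm:main} and Corollary \ref{cor:sets}.
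\end{proof}

\subsection{An overview of the proof}

Write $\alpha:=\dim\mu$, and suppose that $\alpha<\min\{2,h/\chi\}$. From \cite{FR} we take a lower bound for the entropy of projections, whose proof does not involve separation. It leads to the following principle. If, at some scale, $\mu$ is an average of convolutions of small copies of $\mu$ with random measures $\xi$, then the $\xi$ have entropy $o(m)$ over the next $m$ dyadic scales. A first consequence is that a random composition $g$ of length $n$, evaluated at a typical point, has entropy at most $\alpha\chi n+o(n)$ at every exponential scale. So an amount of entropy proportional to $n$ is hidden at finer scales.

The hidden entropy may be spread over very many scales, and may then be almost invisible to convolution. For example, the uniform measure on $\{2^{-j}:1\le j\le2^n\}$ has entropy $n$, but only a proportion $O(2^{-n})$ of its mass can be matched into pairs at any given scale. The sumset bound of \cite{OAI,KK} rules out such behavior for similarities. We do not rule it out directly. Instead, we move the hidden entropy into a single window of $O(n)$ scales.

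To do this we consider a very long composition and resample many of its blocks of length $n$. Each block is resampled only in the range of scales which the preceding maps carry into the chosen window. The alignment of blocks at a common scale also appears in the variance summation method of Kittle \cite{Ki} and in \cite{KK,OAI}. The new point is that all the resampled blocks can be recovered from their combined effect inside the window. Indeed, the effect of the outer blocks is a holomorphic vector field, which is pulled back by a random word before it meets the next block. If $\Phi$ is not linearizable, the pullback is exponentially unlikely to be close to any prescribed value, so cancellations are rare. Tameness provides the regularity of the vector fields needed here. We end up with entropy of order $n$ in a window of length $O(n)$, against the principle above.

\medskip
\noindent\textbf{Structure of the paper.} Section \ref{sec:prelim} collects notation and standard estimates. The entropy increase principle is proved in Section \ref{sec:increase}. Section \ref{sec:linear} deals with linearizable systems by the method of \cite{OAI,KK}. Sections \ref{sec:nonconc} and \ref{sec:nonlinear} contain the non-concentration estimate and the resampling argument. The theorems are deduced in Section \ref{sec:main}, and Proposition \ref{prop:tame} and Corollary \ref{cor:sets} are proved in Section \ref{sec:last}.

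\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation and the setup}

Until the end of Section \ref{sec:main}, $\Phi$ is a holomorphic IFS on $\Omega$ satisfying \ref{M1}, and $p$ is a positive probability vector. Put $K:=K_\Phi$, $\alpha:=\dim\mu$ and $p_{\min}:=\min_ip_i$. After a translation we may assume that $0\in K$. We fix a bounded domain $\Omega_0\supset\overline\Omega$ on which $\Phi$ is still a holomorphic IFS. Unless indicated otherwise, the constants implicit in $O(\cdot)$ and $\asymp$ depend only on these data.

We write $B(z,r)$ for a closed disc, $E^{(r)}$ for the union of the discs $B(z,r)$ with $z\in E$, and $S_az:=az$. The orthogonal projection onto a real line $\ell$ through $0$ is $\pi_\ell$. Measures on $\C$ are compactly supported probability measures, $f\theta$ is a pushforward, and $\theta_A$ is $\theta$ conditioned on $A$.

Let $\Lambda^*$ be the set of finite words, and let $\bU_n$ be a random word of length $n$ with law $(p_u)$. Let $\beta:=p^{\mathbb N}$, and let $\Pi\omega:=\lim_n\varphi_{\omega|_n}(0)$ be the coding map, so that $\mu=\Pi\beta$.

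\subsection{Bounded distortion and related estimates}

Set $r_u:=|\varphi_u'(0)|$. There are $0<\lambda_0\le\lambda<1$ such that, for $u\in\Lambda^*$ and $z,w\in\Omega$,
\begin{gather}
\lambda_0^{|u|}\le|\varphi_u'(z)|\le\lambda^{|u|},\qquad|\varphi_u'(z)|\asymp r_u,\qquad\varphi_u''(z)=O(r_u),\label{eq:bd}\\
|\varphi_u(z)-\varphi_u(w)|\asymp r_u|z-w|,\label{eq:lip}\\
\varphi_u(z)-\varphi_u(w)=\varphi_u'(w)(z-w)\bigl(1+O(|z-w|)\bigr).\label{eq:taylor}
\end{gather}
See \cite[Lemmas 2.2--2.5]{FR}. In particular $r_{uv}\asymp r_ur_v$. By the ergodic theorem,
\begin{equation}\label{eq:lln}
-\tfrac1n\log r_{\bU_n}\to\chi\quad\text{in }L^1.
\end{equation}
For real $t\ge0$, let $\Psi_t$ consist of the words $u$ which satisfy $r_u\le2^{-t}$ and have no proper prefix with this property. Each infinite word has exactly one prefix in $\Psi_t$, and
\begin{equation}\label{eq:cut}
\mu=\sum_{u\in\Psi_t}p_u\cdot\varphi_u\mu,\qquad r_u\asymp2^{-t}\text{ for }u\in\Psi_t.
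\end{equation}

We shall use the following form of the two-constants theorem, which is obtained by applying the three-circles theorem along chains of discs. If $U$ is a domain, $E\subset U$ is compact and $B\subset U$ is a closed disc, then there is $0<\vartheta\le1$ such that every bounded holomorphic $f$ on $U$ satisfies
\begin{equation}\label{eq:two}
\|f\|_E\le\|f\|_B^{\vartheta}\|f\|_U^{1-\vartheta}.
\end{equation}

\begin{lem}\label{lem:tree}
Let $V_1,\ldots,V_J$ be independent copies of $\bU_q$, and let $X$ be a complex random variable. Suppose that, for each $0\le j<J$ and each value of $(V_1,\ldots,V_j)$, there are two values of $V_{j+1}$ for which the resulting sets of possible values of $X$ are at distance greater than $2r$. Then $\PP\{X\in B(z,r)\}\le(1-p_{\min}^q)^J$ for all $z\in\C$.
\end{lem}

\begin{proof}
At each of the $J$ steps, one of the two values makes the event impossible.
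\end{proof}

By \ref{M1}, $K$ is not a singleton, so $\varphi_v(K)\cap\varphi_{v'}(K)=\emptyset$ for some $q$ and $v,v'\in\Lambda^q$. By \eqref{eq:lip}, the distance between $\varphi_{uv}(K)$ and $\varphi_{uv'}(K)$ is at least a constant times $\lambda_0^{|u|}$. Lemma \ref{lem:tree} now gives $\kappa_0>0$ with
\begin{equation}\label{eq:frostman}
\mu(B(z,r))=O(r^{\kappa_0})\quad\text{for }z\in\C\text{ and }r>0.
\end{equation}
In particular, $K$ is infinite.

\subsection{Entropy}

Let $\cD_i$ be the partition of $\C$ into dyadic squares of side $2^{-i}$, and let $\cD_i(z)$ be the square containing $z$. As in \cite{Wa,Va}, we average over translations. For integers $0\le i\le j$ set
\[
H(\theta;i):=\int_{[0,1)^2}H(\delta_x*\theta,\cD_i)\,dx,\qquad H(\theta;j\,|\,i):=H(\theta;j)-H(\theta;i).
\]
The second quantity is the average of $H(\delta_x*\theta,\cD_j\,|\,\cD_i)$. The following facts are immediate from the usual properties of entropy (see \cite[Section 3.1]{Ho1}), and will be used freely.
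\begin{itemize}
\item $H(\theta;i)$ is translation invariant and equals $H(\theta,\cD_i)+O(1)$. For integers $t\ge0$ we have $H(S_{2^t}\theta;i)=H(\theta;i+t)$.
\item $H(\theta;i)$ and $H(\theta;j\,|\,i)$ are concave in $\theta$, and $0\le H(\theta;j\,|\,i)\le2(j-i)$. Consequently $H(\theta*\xi;j\,|\,i)\ge H(\theta;j\,|\,i)$ for every $\xi$.
\item If $|f(z)-f(w)|\asymp2^{-t}|z-w|$ on the support of $\theta$, then $H(f\theta;i+t)=H(\theta;i)+O(1)$.
\item Perturbing a random variable by $O(2^{-i})$ changes the value of $H(\,\cdot\,;i)$ on its law by $O(1)$.
\end{itemize}
Since $\mu$ is exact dimensional, \cite{Yo} gives
\begin{equation}\label{eq:entdim}
H(\mu;i)=\alpha i+o(i).
\end{equation}

The next two bounds are of a standard kind. For the first, compare \cite[Section 2]{OAI}.

\begin{lem}\label{lem:window}
For all $i,m\ge0$ we have $H(\mu;i+m\,|\,i)\le\alpha m+O(1)$.
\end{lem}

\begin{proof}
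For an integer $t\ge0$, concavity together with \eqref{eq:cut} and \eqref{eq:lip} gives
\[
H(\mu;i+t+m\,|\,i+t)\ge\sum_{u\in\Psi_t}p_uH(\varphi_u\mu;i+t+m\,|\,i+t)\ge H(\mu;i+m\,|\,i)-O(1).
\]
Average over $t=0,m,\ldots,(N-1)m$. By \eqref{eq:entdim}, the average of the left-hand side tends to $\alpha m$ as $N\to\infty$.
\end{proof}

\begin{lem}\label{lem:upper}
We have $\alpha\chi\le h$.
\end{lem}

\begin{proof}
Let $g$ have law $\nu_n$, and let $s:=\lfloor\chi n\rfloor$. Since $\mu=\E(g\mu)$,
\[
H(\mu,\cD_s)\le H(\nu_n)+\E H(g\mu,\cD_s)\le H(\nu_n)+2\E\bigl|s+\log|g'(0)|\bigr|+O(1).
\]
Divide by $n$, and use \eqref{eq:lln} and \eqref{eq:entdim}.
\end{proof}

\subsection{Non-saturation}

\begin{defn}\label{def:nonsat}
We call $\mu$ \emph{non-saturated} if there is $\gamma>0$ such that, for all sufficiently large $m$, all $u\in\Lambda^*$ and all lines $\ell$,
\[
H(\pi_\ell S_{1/r_u}\varphi_u\mu,\cD_m)\ge(\alpha-1+\gamma)m.
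\]
\end{defn}

This is trivially the case when $\alpha<1$. For larger $\alpha$ we use \cite[Proposition 4.2]{FR}, with the map $\psi$ there equal to the identity. It is proved in \cite{FR} without any separation assumption.

\begin{prop}[Feng--Rapaport]\label{prop:FR}
If \ref{M1}--\ref{M3} hold and $\alpha<2$, then $\mu$ is non-saturated.
\end{prop}

\section{An entropy increase result}\label{sec:increase}

In this section $\mu$ is assumed to be non-saturated. Our aim is the following statement. It is essential that it is uniform in $s$.

\begin{prop}\label{prop:room}
For every $C>1$ and $\epsilon>0$ there are $\eta>0$ and $m_0\ge1$ such that the following holds for all integers $m\ge m_0$ and $s\ge0$. Let $\cR$ be a $\sigma$-algebra of events, let $\cE\in\cR$ satisfy $\PP(\cE)\ge1-\eta$, and let $a\in\C$ and $u\in\Lambda^*$ be $\cR$-measurable. Let $X,T,Z$ be complex random variables such that
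\begin{enumerate}
\item $X$ and $Z$ have law $\mu$, and $Z$ is independent of $(\cR,T)$;
\item the conditional law $\xi$ of $T$ given $\cR$ is finitely supported;
\item on $\cE$ we have $C^{-1}\le2^s|a|r_u\le C$ and $|X-T-a\varphi_u(Z)|\le C2^{-s-m}$.
\end{enumerate}
Then $\E H(\xi;s+m\,|\,s)\le\epsilon m$.
\end{prop}

We prove it by decomposing $\xi$ into two-point measures. This method is due to Varj\'u \cite{Va}, and was used in \cite{OAI} on the line.

\subsection{Pair mass}

Let $\xi$ be finitely supported and let $i\ge0$. Define $c_i(\xi)$ to be the maximum of
\[
\PP\{2^{-i}\le|T-T'|<2^{1-i}\}
\]
over all exchangeable pairs $(T,T')$ with marginals $\xi$. This is the pair capacity of \cite{OAI}.

\begin{lem}\label{lem:pairs}
For integers $0\le s\le t$ we have $H(\xi;t\,|\,s)=O\bigl(1+\sum_{j=s}^tc_j(\xi)^{1/4}\bigr)$.
\end{lem}

\begin{proof}
Fix $i\ge0$. Let $x$ be uniform in $[0,1)^2$, let $T$ be independent of $x$ with law $\xi$, and let $T'$ be a conditionally independent copy of $T$ given $x$ and $\cD_i(T+x)$. The pair $(T,T')$ is exchangeable and $|T-T'|<2^{1-i}$. Let $\rho$ be the probability that $\cD_{i+1}(T+x)\ne\cD_{i+1}(T'+x)$. If this occurs and $|T-T'|<2^{1-j}$, then $T+x$ lies within $2^{1-j}$ of a grid line of $\cD_{i+1}$, an event of probability $O(2^{i-j})$. Hence
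\[
\rho\le\sum_{j\ge i}\min\{c_j(\xi),O(2^{i-j})\}=O\Bigl(\sum_{j\ge i}\bigl(2^{i-j}c_j(\xi)\bigr)^{1/2}\Bigr).
\]
A probability vector $(a_1,\ldots,a_4)$ has entropy $O((1-\max a_l)^{1/2})$, and $1-\max a_l\le1-\sum a_l^2$. By Jensen's inequality,
\[
H(\xi;i+1\,|\,i)=O(\rho^{1/2})=O\Bigl(\sum_{j\ge i}2^{(i-j)/4}c_j(\xi)^{1/4}\Bigr).
\]
Sum over $s\le i<t$, using $c_j(\xi)\le1$ for $j>t$.
\end{proof}

\subsection{Entropy growth under convolution}

Let $\Theta_C$ consist of $\delta_0$ and of all the measures $S_a\varphi_u\mu$ with $C^{-1}\le|a|r_u\le C$. Put $\zeta_b:=\frac12(\delta_0+\delta_b)$.

\begin{lem}\label{lem:gain}
For every $C>1$ there are an integer $L\ge1$ and $c>0$ such that
\[
H(\theta*\zeta_b;i\,|\,i-L)\ge H(\theta;i\,|\,i-L)+c
\]
whenever $\theta\in\Theta_C$, $i\ge L$ and $2^{-i}\le|b|<2^{1-i}$.
\end{lem}

\begin{proof}
Implicit constants may depend on $C$. Consider the pseudometric
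\[
d_j(\theta,\theta'):=\frac12\int_{[0,1)^2}\sum_{D\in\cD_j}|\delta_x*\theta(D)-\delta_x*\theta'(D)|\,dx,
\]
which is unchanged when both measures are translated by the same amount. Put $\tau_j:=d_j(\theta,\delta_b*\theta)$. If two probability vectors are at total variation distance $t$, then the entropy of their average exceeds the average of their entropies by at most $t$ and, by Pinsker's inequality, by at least $t^2/2$. Therefore
\begin{equation}\label{eq:JS}
\tau_j^2/2\le H(\theta*\zeta_b;j)-H(\theta;j)\le\tau_j.
\end{equation}
A randomly translated grid of level $j$ separates $z$ from $z+b$ with probability at most $2^{j+1}|b|$, so $\tau_{i-L}\le2^{2-L}$. It thus suffices to find $m$ and $\tau_*>0$, independent of $\theta$, $i$ and $b$, such that $\tau_i\ge\tau_*$ when $i\ge m$. The lemma then follows from \eqref{eq:JS} for large $L$.

For $\theta=\delta_0$ we have $\tau_i\ge1/2$. Let $\theta=S_a\varphi_u\mu$, let $m$ be large, let $i\ge m$, and let $\sigma$ be uniform on $\{jb:0\le j<2^m\}$. For $v\in\Psi_{i-m}$ put $\theta_v:=S_a\varphi_{uv}\mu$, and note that $|a|r_{uv}\asymp2^{m-i}$. Let $\ell$ be perpendicular to $b$, and let $Y$ and $Y'$ be independent with laws $\theta_v$ and $\sigma$. Then $\pi_\ell(Y+Y')=\pi_\ell Y$. Given $Y$, the coordinate of $Y+Y'$ in the direction of $b$ has entropy $m-O(1)$ at level $i$. By the chain rule and non-saturation,
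\[
H(\theta_v*\sigma;i)\ge H(\pi_\ell\theta_v;i)+m-O(1)\ge(\alpha+\gamma)m-O(1).
\]
The support of $\theta_v*\sigma$ has diameter $O(2^{m-i})$. By concavity and Lemma \ref{lem:window}, we get
\begin{equation}\label{eq:gap}
H(\theta*\sigma;i\,|\,i-m)-H(\theta;i\,|\,i-m)\ge\gamma m-O(1).
\end{equation}

Two probability vectors on $\cD_i$ at total variation distance $t$ have a common part of mass $1-t$. By concavity and the convexity bound, their conditional entropies given $\cD_{i-m}$ differ by at most $2mt+1$. Also $d_i(\theta,\theta*\sigma)\le2^m\tau_i$, by the triangle inequality. So the left-hand side of \eqref{eq:gap} is at most $m2^{m+1}\tau_i+1$. For a fixed large $m$ this gives $\tau_i\ge\gamma2^{-m-2}$.
\end{proof}

\begin{lem}\label{lem:sum}
For $\theta\in\Theta_C$, finitely supported $\xi$, and integers $0\le s\le t$,
\[
\sum_{i=s}^tc_i(\xi)=O_C\bigl(1+H(\theta*\xi;t\,|\,s)-H(\theta;t\,|\,s)\bigr).
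\]
\end{lem}

\begin{proof}
The sequence $\Delta_i:=H(\theta*\xi;i)-H(\theta;i)$ is nondecreasing. If $(T,T')$ attains $c_i(\xi)$, then $\xi=\E(\delta_T*\zeta_{T'-T})$. Concavity and Lemma \ref{lem:gain} give $\Delta_i-\Delta_{i-L}\ge c\cdot c_i(\xi)$ for $i\ge L$. The sum of the left-hand sides over $s+L\le i\le t$ is at most $L(\Delta_t-\Delta_s)$, and at most $L$ indices remain.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:room}]
Error terms may depend on $C$, but not on $s$ or on the random variables. On $\cE$ set $\theta:=S_{2^sa}\varphi_u\mu\in\Theta_C$, $\xi':=S_{2^s}\xi$, and
\[
\Delta:=H(\theta*\xi';m\,|\,0)-H(\theta;m\,|\,0)\ge0.
\]
By \eqref{eq:lip} and \eqref{eq:entdim}, $H(\theta;m\,|\,0)=\alpha m+o(m)$ uniformly. The conditional laws of $X$ given $\cR$ average to $\mu$. Hence Lemma \ref{lem:window} and concavity yield
\[
\alpha m+O(1)\ge H(\mu;s+m\,|\,s)\ge(1-\eta)\alpha m+\E(1_\cE\Delta)-o(m).
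\]
Thus $\E(1_\cE\Delta)\le2\eta m+o(m)$. By Lemmas \ref{lem:pairs} and \ref{lem:sum} and H\"older's inequality, on $\cE$ we have $H(\xi';m\,|\,0)=O(m^{3/4}(1+\Delta)^{1/4})$. It follows that
\[
\E H(\xi;s+m\,|\,s)\le O(m)\bigl(\eta+o(1)\bigr)^{1/4}+2\eta m,
\]
which is at most $\epsilon m$ if $\eta$ is small and $m$ is large.
\end{proof}

\subsection{Entropy at exponential scales}

The following is an analogue of \cite[Theorem 1.4]{Ho1}.

\begin{prop}\label{prop:exp}
Let $g$ and $Y$ be independent, with laws $\nu_n$ and $\mu$. For each fixed integer $A\ge1$,
\[
H\bigl(\cD_{An}(g(Y))\,\big|\,Y\bigr)\le\alpha\chi n+o(n).
\]
\end{prop}

\begin{proof}
Let $C$ be a large constant, let $\epsilon>0$, take $\eta$ and $m_0$ from Proposition \ref{prop:room}, and fix a large $m\ge m_0$. Write $Y=\Pi\omega$, where $\omega$ has law $\beta$ and is independent of $g$. Put $J:=\lfloor-\log|g'(0)|\rfloor$, and let $a$ be the centre of $\cD_{J+m}(g'(Y))$. Then $|a|\asymp2^{-J}$, and the pair $(J,a)$ takes $O(n4^m)$ values. Let $\cR$ be generated by $(\omega,J,a)$, and let $\xi$ be the conditional law of $g(Y)$ given $\cR$.

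Put $s_0:=\lceil(\chi+\epsilon)n\rceil$ and $\cE:=\{J\le s_0-m\}$. By \eqref{eq:lln}, $\PP(\cE)\ge1-\eta$ for large $n$. Given $s\ge s_0$, let $u$ be the prefix of $\omega$ in $\Psi_{\max\{s-J,0\}}$, let $Z$ have law $\mu$ and be independent of $(g,\omega)$, and set $X:=g(\varphi_u(Z))$. By \eqref{eq:cut}, $\varphi_u(Z)$ has law $\mu$ given $g$, so $X$ has law $\mu$. On $\cE$ we have $|a|r_u\asymp2^{-s}$ and $|\varphi_u(Z)-Y|=O(2^{J-s})=O(2^{-m})$. Hence, by \eqref{eq:taylor},
\[
X=\bigl(g(Y)-aY\bigr)+a\varphi_u(Z)+O(2^{-s-m})\quad\text{on }\cE.
\]
As $aY$ is $\cR$-measurable, Proposition \ref{prop:room} gives $\E H(\xi;s+m\,|\,s)\le\epsilon m$.

By concavity, $\E H(\xi;s_0)\le H(\mu;s_0)$. Summing over $s=s_0,s_0+m,\ldots$ we obtain
\[
\E H(\xi;An)\le\alpha(\chi+\epsilon)n+\epsilon An+o(n).
\]
The entropy in the statement exceeds this by at most $H(J,a)+O(1)=o(n)$, and $\epsilon$ is arbitrary.
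\end{proof}

\section{The linearizable case}\label{sec:linear}

\begin{prop}\label{prop:linear}
If every $\varphi_i$ is a similarity and $\mu$ is non-saturated, then $h\le\alpha\chi$.
\end{prop}

We claim no novelty for this statement; see the extension to the plane reported in \cite{KK}. A proof is included because it is short at this point. Its key step, the small size of iterated sumsets, is the idea of \cite{OAI,KK}. Conditioning on the linear parts of blocks goes back to \cite{GSSY}.

\begin{proof}
Fix $q\ge1$, let $n=qN$, and let $g=g_1\circ\cdots\circ g_N$, where the $g_j$ are independent with law $\nu_q$. Let $\cR$ be generated by the constants $g_1',\ldots,g_N'$, each of which takes at most $(q+1)^{|\Lambda|}$ values. Put $a:=g'$, and let $\xi$ be the conditional law, given $\cR$, of
\begin{equation}\label{eq:digits}
g(0)=\sum_{j=1}^Ng_1'\cdots g_{j-1}'\,g_j(0).
\end{equation}
Choose an integer $A\ge\log(1/\lambda_0)$ and put $s:=An$, so that $J:=\lfloor-\log|a|\rfloor\le s$. Given $\cR$, the value $g(0)$ determines $g$, and $g(y)=g(0)+ay$. By this and Proposition \ref{prop:exp},
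\begin{equation}\label{eq:lin1}
\E H(\xi)\ge hn-N|\Lambda|\log(q+1),\qquad\E H(\xi;s)\le\alpha\chi n+o(n).
\end{equation}

We have $\E(\xi*S_a\mu)=\mu$. For $t\ge s$, concavity and Lemma \ref{lem:window} give
\begin{align*}
\E\bigl(H(\xi*S_a\mu;t\,|\,s)&-H(S_a\mu;t\,|\,s)\bigr)\\
&\le H(\mu;t\,|\,s)-\E H(\mu;t-J\,|\,s-J)+O(1)\\
&=\E\bigl(H(\mu;t\,|\,t-J)+H(\mu;s-J)\bigr)-H(\mu;s)+O(1)\\
&\le\alpha s-H(\mu;s)+O(1).
\end{align*}
The last expression is $o(n)$ and does not depend on $t$. Applying Lemma \ref{lem:sum} to $S_{2^Ja}\mu$ and $S_{2^J}\xi$, we conclude that
\begin{equation}\label{eq:lin2}
\E\sum_{i\ge s}c_i(\xi)=o(n).
\end{equation}

Let $l\ge1$ and suppose that $c_i(\xi)\ge2^{-l}$. Take $2^l$ independent pairs attaining $c_i(\xi)$, and swap the first one whose distance lies in $[2^{-i},2^{1-i})$, if there is one. The sums of the first coordinates before and after the swap form an exchangeable pair. So the convolution power $\xi^{*2^l}$ satisfies $c_i(\xi^{*2^l})\ge1-(1-2^{-l})^{2^l}\ge1/2$. On the other hand, by \eqref{eq:digits}, $\xi^{*2^l}$ has at most $(2^l+1)^{N|\Lambda|^q}$ atoms. Lemma \ref{lem:sum} with $\theta=\delta_0$ therefore gives
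\[
\#\{i\ge0:c_i(\xi)\ge2^{-l}\}=O\bigl(1+H(\xi^{*2^l})\bigr)=O_q(nl).
\]
Consequently, for each $l_0\ge1$,
\[
\sum_{i\ge s}c_i(\xi)^{1/4}\le2^{l_0}\sum_{i\ge s}c_i(\xi)+O_q(n)\sum_{l>l_0}l2^{-l/4}.
\]
By \eqref{eq:lin2}, and since $l_0$ is arbitrary, the expectation of the left-hand side is $o(n)$. Letting $t\to\infty$ in Lemma \ref{lem:pairs}, we get $\E(H(\xi)-H(\xi;s))=o(n)$. Now \eqref{eq:lin1} gives $h\le\alpha\chi+|\Lambda|\log(q+1)/q$, and we let $q\to\infty$.
\end{proof}

\begin{cor}\label{cor:linear}
If $\Phi$ is linearizable and $\mu$ is non-saturated, then $h\le\alpha\chi$.
\end{cor}

\begin{proof}
Let $\psi\circ\varphi_u=a_u\psi+b_u$ for $u\in\Lambda^*$. The maps $z\mapsto a_iz+b_i$ form a holomorphic IFS on a large disc, with self-similar measure $\psi\mu$. Since $\psi$ is bi-Lipschitz on $K$, we have $|a_u|\asymp r_u$, and the conjugation preserves $\alpha$, $\chi$ and $h$. It remains to check that $\psi\mu$ is non-saturated. By Taylor's theorem, for $z\in K$,
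\[
\psi(z)-\psi(0)=a_u^{-1}\psi'(\varphi_u(0))\bigl(\varphi_u(z)-\varphi_u(0)\bigr)+O(r_u).
\]
Given a large $m$, take $u$ with $r_u\le2^{-m}$. Definition \ref{def:nonsat} then gives $H(\pi_\ell\psi\mu,\cD_m)\ge(\alpha-1+\gamma)m-O(1)$ for all $\ell$. This suffices, since the normalized cylinder measures of $\psi\mu$ are isometric images of $\psi\mu$.
\end{proof}

\section{Non-concentration of pullbacks}\label{sec:nonconc}

For a holomorphic function $f$ on $\Omega$ and $w\in\Lambda^*$, let
\[
w^*f:=\frac{f\circ\varphi_w}{\varphi_w'}
\]
be the pullback of $f$, regarded as a vector field. This section is devoted to the following estimate.

\begin{prop}\label{prop:nonconc}
If $\Phi$ is not linearizable, then there is $\kappa>0$ with the following property. Let $D\ge1$, and let $f\ne0$ be holomorphic on $\Omega$ with $\|f\|_\Omega\le2^D\|f\|_K$. Let $Y$ and $b$ be complex random variables, $Y$ having law $\mu$, and let $W$ be a copy of $\bU_k$ independent of $(Y,b)$. Then
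\[
\PP\bigl\{|W^*f(Y)-b|<2^{-k}|b|\bigr\}=O(D2^{-\kappa k}).
\]
\end{prop}

\subsection{Flatness on typical cylinders}

Call a holomorphic function $f$ on $\Omega$ \emph{flat} if $0<\sup_\Omega|f|\le2\inf_\Omega|f|$.

\begin{lem}\label{lem:flat}
There is $\kappa_1>0$ such that the following holds. If $E\subset\Omega$ is compact, $D\ge1$, and $f\ne0$ is holomorphic on $\Omega$ with $\|f\|_\Omega\le2^D\|f\|_E$, then
\[
\PP\{f\circ\varphi_{\bU_k}\text{ is not flat}\}=O_E(D2^{-\kappa_1k}).
\]
\end{lem}

\begin{proof}
Implicit constants may depend on $E$. Fix $0<\rho<1$ with $K^{(20\rho)}\subset\Omega$, and cover $K^{(\rho)}$ by finitely many discs $B$ of radius $\rho$ centred in $K^{(\rho)}$. By \eqref{eq:two}, each $B$ contains a point $z_B$ with $|f(z_B)|\ge2^{-O(D)}\|f\|_\Omega$. Jensen's formula on $B(z_B,8\rho)$ shows that $f$ has $O(D)$ zeros $z_j$ in $B(z_B,4\rho)$, counted with multiplicity. By Landau's lemma \cite[Section 3.9, Lemma $\alpha$]{Ti},
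\[
\frac{f'(z)}{f(z)}=\sum_j\frac1{z-z_j}+O(D)\quad\text{for }z\in B(z_B,2\rho)\supset B.
\]
Hence there is a set $\mathcal Z$ of $O(D)$ points such that, for $0<r\le1$, we have $f'/f=O(D/r)$ at all points of $K^{(\rho)}$ whose distance from $\mathcal Z$ is at least $r$.

We may assume that $k$ is large and that $D\lambda^{k/2}$ is smaller than a suitable constant, as otherwise the assertion is trivial for small $\kappa_1$. Take $r:=\lambda^{k/2}$. The set $\varphi_{\omega|_k}(\Omega)$ lies in a disc of radius $O(\lambda^k)$ about $\Pi\omega$. If $\Pi\omega$ is at distance at least $2r$ from $\mathcal Z$, then $\log|f|$ oscillates on this disc by $O(D\lambda^{k/2})\le1$, so $f\circ\varphi_{\omega|_k}$ is flat. By \eqref{eq:frostman}, the remaining $\omega$ have measure $O(Dr^{\kappa_0})$.
\end{proof}

\subsection{The pre-Schwarzian cocycle}

Put $N_u:=\varphi_u''/\varphi_u'$. By \eqref{eq:bd} these functions are uniformly bounded on $\Omega$, and the chain rule gives
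\begin{equation}\label{eq:cocycle}
N_{uv}=N_v+\varphi_v'\cdot(N_u\circ\varphi_v)=N_v+O(\lambda^{|v|}).
\end{equation}
This cocycle underlies the separation criteria of \cite{BKT,Ka}. The next lemma is a form of the familiar alternative between linearizability and Dolgopyat's uniform non-integrability condition \cite{Do}.

\begin{lem}\label{lem:uni}
If $\Phi$ is not linearizable, then there is $\kappa_2>0$ such that
\[
\PP\{N_{\bU_k}(y)\in B(z,r)\}=O(r^{\kappa_2}+2^{-\kappa_2k})
\]
for all $y\in K$, $z\in\C$, $r>0$ and $k\ge1$.
\end{lem}

\begin{proof}
Let $d_k(y):=\operatorname{diam}\{N_u(y):u\in\Lambda^k\}$. By \eqref{eq:cocycle}, $d_k$ converges uniformly on $K$ to a continuous function $d$, and $d(y)\ge|\varphi_i'(y)|\,d(\varphi_i(y))$ for $i\in\Lambda$. So the zero set of $d$ is closed and is mapped into itself by each $\varphi_i$. It is therefore empty or equal to $K$.

Suppose that it equals $K$. Fix $j\in\Lambda$, and let $j^k$ be the word made of $k$ copies of $j$. By \eqref{eq:lip} and Montel's theorem, a subsequence of $(\varphi_{j^k}-\varphi_{j^k}(0))/r_{j^k}$ converges locally uniformly to a bi-Lipschitz holomorphic map $\psi$ on $\Omega$. For $i\in\Lambda$ we have $N_{j^ki}-N_{j^{k+1}}\to0$ on $K$ because $d=0$, and $N_{j^{k+1}}-N_{j^k}\to0$ by \eqref{eq:cocycle}. Thus $(\psi\circ\varphi_i)''/(\psi\circ\varphi_i)'=\psi''/\psi'$ on $K$. As $K$ is infinite and compact, this holds on $\Omega$. So $(\psi\circ\varphi_i)'/\psi'$ is constant for each $i$, and $\Phi$ is linearizable, contrary to our assumption.

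Hence $d\ge c$ on $K$ for some $c>0$. By \eqref{eq:cocycle}, for a fixed large $q$ the following holds: for each $x\in K$ there are $v,v'\in\Lambda^q$ with $|N_{wv}(x)-N_{w'v'}(x)|\ge c/2$ for all $w,w'\in\Lambda^*$. Given $u\in\Lambda^*$, we apply this at $x=\varphi_u(y)$ and get
\[
|N_{wvu}(y)-N_{w'v'u}(y)|\ge c\lambda_0^{|u|}/2\quad\text{for all }w,w'\in\Lambda^*.
\]
Now read $\bU_k$ from right to left in blocks of length $q$. Lemma \ref{lem:tree} applies with any $J\le k/q$ for which $c\lambda_0^{qJ}>4r$, and the result follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:nonconc}}

We may assume that $k$ is large. Write $w\in\Lambda^k$ as $w_1w_2$ with $|w_1|=\lfloor k/2\rfloor$, and call $w$ regular if $F:=f\circ\varphi_{w_1}$ is flat. By Lemma \ref{lem:flat}, $W$ fails to be regular with probability $O(D2^{-\kappa_1k/2})$. For regular $w$, Cauchy's estimate gives $F'/F=O(1)$ on $K$. Since $w^*f=(F\circ\varphi_{w_2})/\varphi_w'$, we then have
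\begin{equation}\label{eq:regular}
\sup_\Omega|w^*f|=O\bigl(\inf_\Omega|w^*f|\bigr),\qquad\frac{(w^*f)'}{w^*f}=-N_w+O(\lambda^{k/2})\text{ on }K.
\end{equation}

Let $P$ be the probability that $W$ is regular and $|W^*f(Y)-b|<2^{-k}|b|$. Let $\widetilde W$ be a further independent copy of $\bU_k$, and put $R:=W^*f/\widetilde W^*f$. Conditioning on $(Y,b)$ and applying the Cauchy--Schwarz inequality, we obtain
\[
P^2\le\PP\bigl\{W,\widetilde W\text{ are regular and }|R(Y)-1|\le2^{2-k}\bigr\}.
\]
Set $t:=\max\{2^{-k/4},\lambda^{k/4}\}$, so that $2^{2-k}\le t^3$ and $\lambda^{k/2}\le t^2$. By Lemma \ref{lem:uni}, we have $|N_W(Y)-N_{\widetilde W}(Y)|\ge4t$ outside an event of probability $O(t^{\kappa_2})$. If this inequality holds together with the last displayed event, then \eqref{eq:regular} gives $|R'(Y)|\ge t$.

Fix regular values of $W$ and $\widetilde W$, and consider
\[
A:=\{y\in K:|R(y)-1|\le t^3\text{ and }|R'(y)|\ge t\}.
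\]
If $A$ is nonempty, then $R=O(1)$ on $\Omega$ by \eqref{eq:regular}, and so $R''=O(1)$ on a fixed neighborhood of $K$. Hence there is a constant $c>0$ such that any $y,y'\in A$ with $|y-y'|\le ct$ satisfy
\[
\tfrac t2|y-y'|\le|R(y)-R(y')|\le2t^3,
\]
that is, $|y-y'|\le4t^2$. Use \eqref{eq:cut} to write $\mu$ as an average of measures $\varphi_u\mu$ with $r_u\asymp t$ and $\operatorname{diam}\varphi_u(K)\le ct$. For each such $u$, the set $K\cap\varphi_u^{-1}(A)$ has diameter $O(t)$. Thus $\mu(A)=O(t^{\kappa_0})$ by \eqref{eq:frostman}. Altogether $P^2=O(t^{\kappa_0}+t^{\kappa_2})$, which proves the proposition.\qed

\section{The non-linearizable case}\label{sec:nonlinear}

\begin{prop}\label{prop:nonlinear}
If $\Phi$ is tame and not linearizable, and $\mu$ is non-saturated, then $h\le\alpha\chi$.
\end{prop}

The proof occupies the whole section. Assume, for a contradiction, that
\[
\delta:=(h-\alpha\chi)/3>0.
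\]

\subsection{Parameters and clusters}

Let $C$ and $E$ be as in the definition of tameness. We let $n\to\infty$ through the integers for which \eqref{eq:tame} holds. Put $C_1:=\lceil3\log(1/\lambda_0)\rceil+1$. For integers $1\le A_1\le A_2$, independent of $n$, set
\begin{gather*}
l:=A_1n,\qquad k:=A_2n,\qquad L:=C_1k,\qquad m:=2L+2k,\qquad t_*:=m+2L,\\
Q:=|\Lambda|^n,\qquad M:=|\Lambda|^lQ(L+1).
\end{gather*}
We choose first $A_1$ and then $A_2$ so large that $Q\le2^k$ and
\begin{equation}\label{eq:params}
Q^2C^n2^{-\kappa_1l}\to0,\qquad MQ\lambda^k\to0,\qquad Mm2^{\delta n-\kappa k}\to0,
\end{equation}
where $\kappa_1$ and $\kappa$ come from Lemma \ref{lem:flat} and Proposition \ref{prop:nonconc}. Note that $m$ and $t_*$ are fixed multiples of $n$.

Let $\mathcal G$ be the support of $\nu_n$, a set of at most $Q$ maps. Call $v\in\Lambda^l$ \emph{good} if $(g-\tilde g)\circ\varphi_v$ is flat for all distinct $g,\tilde g\in\mathcal G$. By \eqref{eq:tame}, Lemma \ref{lem:flat} and \eqref{eq:params}, the word $\bU_l$ is good with probability $1-o(1)$. This is the only use of tameness.

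For good $v$ and $t\in\R$, join $g,\tilde g\in\mathcal G$ by an edge when $\|(g-\tilde g)\circ\varphi_v\|_\Omega\le2^{-t}$, and let $\cP_{v,t}$ be the partition of $\mathcal G$ into connected components. If $v$ is not good, let $\cP_{v,t}$ be the partition into singletons. In either case $\cP_{v,t}$ becomes finer as $t$ grows, and consists of singletons for large $t$. Moreover,
\begin{align}
\|(g-\tilde g)\circ\varphi_v\|_\Omega&\le Q2^{-t}&&\text{if }\cP_{v,t}(g)=\cP_{v,t}(\tilde g),\label{eq:same}\\
\inf_\Omega|(g-\tilde g)\circ\varphi_v|&>2^{-t-1}&&\text{if }\cP_{v,t}(g)\ne\cP_{v,t}(\tilde g)\text{ and }v\text{ is good}.\label{eq:diff}
\end{align}
The entropy hidden below the scale $2^{-t}$ is measured by
\[
e(t):=\sum_{v\in\Lambda^l}p_v\bigl(H(\nu_n)-H(\nu_n,\cP_{v,t})\bigr).
\]
This function is nonincreasing and vanishes for large $t$.

\begin{lem}\label{lem:hidden}
For large $n$ we have $e(t_*)\ge2\delta n$.
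\end{lem}

\begin{proof}
If $v$ is good and $y\in\varphi_v(K)$, then by \eqref{eq:diff} the square $\cD_{t_*+2}(g(y))$ determines the atom $\cP_{v,t_*}(g)$. Since $\mu=\sum_vp_v\cdot\varphi_v\mu$, Proposition \ref{prop:exp} gives
\[
\sum_{v\text{ good}}p_vH(\nu_n,\cP_{v,t_*})\le\alpha\chi n+o(n).
\]
The other words contribute $o(n)$ to the full sum, while $H(\nu_n)\ge hn$.
\end{proof}

Fix a large $n$, and then an integer $s>t_*$ with $e(s)=0$. We have no upper bound for $s$, and none of the estimates below depends on it.

\subsection{The resampling construction}

For $j\ge1$ let $W_j$, $g_j$, $V_j$ be independent, with $W_j$ distributed as $\bU_k$, $g_j$ according to $\nu_n$, and $V_j$ as $\bU_l$. Put $G_0:=\mathrm{id}$ and
\[
F_j:=\varphi_{W_j}\circ g_j\circ\varphi_{V_j},\qquad G_j:=F_1\circ\cdots\circ F_j,\qquad t_j:=s+\log|G_{j-1}'(0)|.
\]
Then $t_1=s$, and $1\le t_j-t_{j+1}\le L$ by \eqref{eq:bd}. Let $\tau$ be the first $j$ with $t_j\le t_*$. This is a bounded random variable, and
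\begin{equation}\label{eq:tj}
t_j\ge m\quad\text{for }j\le\tau+1.
\end{equation}

At step $j$ we define a random probability measure $\theta_j$ on $\mathcal G$. Let $P_j:=\cP_{V_j,t_j}(g_j)$. In each atom $P\subset P_j$ of the finer partition $\cP_{V_j,t_j+L}$ we select one map $g_{j,P}$. If $g_j\in P$ we take $g_{j,P}:=g_j$. Otherwise we draw $g_{j,P}$ from $(\nu_n)_P$, using fresh randomness. Set
\[
\theta_j:=\sum_{P\subset P_j}\frac{\nu_n(P)}{\nu_n(P_j)}\,\delta_{g_{j,P}}.
\]

Let $\omega$ have law $\beta$ and be independent of all the above, and put $y:=\Pi\omega$. Let $\cR$ be generated by $\omega$ and $(W_j,g_j,V_j,\theta_j)_{j\ge1}$. Conditionally on $\cR$, draw maps $\tilde g_j$ and $\hat g_j$ from $\theta_j$, for $j\ge1$, all independently. Define $\tilde F_j,\tilde G_j$ and $\hat F_j,\hat G_j$ in the same way as $F_j,G_j$, with $g_j$ replaced by $\tilde g_j$ and by $\hat g_j$ respectively. The numbers $t_j$ and $\tau$ always refer to the original sequence. Finally, put
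\[
\tilde T:=\tilde G_\tau(y),\qquad\hat T:=\hat G_\tau(y),
\]
and let $\xi$ be the conditional law of $\tilde T$ given $\cR$.

Let $\cF_j$ be generated by $(W_i,g_i,V_i,\theta_i,\tilde g_i,\hat g_i)_{i\le j}$. Then $t_j$ and the event $\{j\le\tau\}$ are $\cF_{j-1}$-measurable. Given $\cF_{j-1}$, $W_j$, $V_j$ and $P_j$, each $g_{j,P}$ has law $(\nu_n)_P$, so $\tilde g_j$ has law $(\nu_n)_{P_j}$. Averaging over $P_j$, we see that $(W_j,\tilde g_j,V_j)$ is independent of $\cF_{j-1}$ and has the same law as $(W_j,g_j,V_j)$. By the stationarity of $\mu$, for each $j\ge0$ the measures $\tilde F_{j+1}\cdots\tilde F_i\mu$, $i\ge j$, form a martingale. Optional stopping shows that, on $\{j\le\tau\}$,
\begin{equation}\label{eq:stationary}
Y_j:=\tilde F_{j+1}\circ\cdots\circ\tilde F_\tau(y)\quad\text{has law }\mu\text{ given }\cF_j.
\end{equation}

Call step $j$ \emph{active} if $\cP_{v,t_j}\ne\cP_{v,t_j+L}$ for some $v\in\Lambda^l$. This is an $\cF_{j-1}$-measurable event, and at an inactive step $\tilde g_j=\hat g_j=g_j$. For each $v$, the partition $\cP_{v,t}$ changes at fewer than $Q$ values of $t$, and each of these lies in at most $L+1$ of the intervals $[t_j,t_j+L]$. So there are always at most $M$ active steps.

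\begin{lem}\label{lem:close}
For all $j$ we have $\|\tilde G_j-G_j\|_\Omega\le2^{-s}$ and $\|\hat G_j-G_j\|_\Omega\le2^{-s}$.
\end{lem}

\begin{proof}
Write
\[
\tilde G_j-G_j=\sum_{i=1}^j\bigl(G_{i-1}\circ\tilde F_i-G_{i-1}\circ F_i\bigr)\circ\tilde F_{i+1}\circ\cdots\circ\tilde F_j.
\]
Only active steps contribute. The map $G_{i-1}\circ\varphi_{W_i}$ has Lipschitz constant $O(2^{t_i-s}\lambda^k)$, so by \eqref{eq:same} each term is $O(Q\lambda^k2^{-s})$. The claim follows from \eqref{eq:params}. The same argument applies to $\hat G_j$.
\end{proof}

\subsection{Collisions are rare}

Let $\mathcal C$ be the event that $|\tilde T-\hat T|\le2^{1-s-m}$ although $\tilde g_j\ne\hat g_j$ for some $j\le\tau$.

\begin{lem}\label{lem:collision}
We have $\PP(\mathcal C)=O(Mm2^{-\kappa k})$.
\end{lem}

\begin{proof}
Let $\mathcal C_j$ be the part of $\mathcal C$ on which $j$ is the largest index, not exceeding $\tau$, with $\tilde g_j\ne\hat g_j$. On $\{j\le\tau\}$ define
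\[
\tilde x:=\tilde g_j(\varphi_{V_j}(Y_j)),\quad\hat x:=\hat g_j(\varphi_{V_j}(Y_j)),\quad b:=\hat x-\tilde x,\quad f:=\frac{\tilde G_{j-1}-\hat G_{j-1}}{\hat G_{j-1}'}.
\]
The function $f$ is $\cF_{j-1}$-measurable. The word $W_j$ plays no part in the choice of $\theta_j$. Together with \eqref{eq:stationary}, this shows that, given $\cF_{j-1}$, the word $W_j$ is independent of $(\tilde x,b)$ and the point $\tilde x$ has law $\mu$.

Lemma \ref{lem:close} and Cauchy's estimate give $\hat G_{j-1}'(0)=G_{j-1}'(0)+O(2^{-s})$. By \eqref{eq:tj} and \eqref{eq:bd} it follows that $|\hat G_{j-1}'|\asymp2^{t_j-s}$ on $\Omega$, and hence
\begin{equation}\label{eq:fsup}
\|f\|_\Omega=O(2^{-t_j}).
\end{equation}

Suppose that $\mathcal C_j$ occurs. Then step $j$ is active and $V_j$ is good. The maps $\tilde g_j$ and $\hat g_j$ lie in one atom of $\cP_{V_j,t_j}$, and in different atoms of $\cP_{V_j,t_j+L}$. By \eqref{eq:same}, \eqref{eq:diff} and \eqref{eq:tj},
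\begin{equation}\label{eq:b}
2^{-t_j-L-1}\le|b|\le Q2^{-t_j}\le2^{-2k}.
\end{equation}
The two sequences agree after step $j$, so $\tilde T=\tilde G_{j-1}(\varphi_{W_j}(\tilde x))$ and $\hat T=\hat G_{j-1}(\varphi_{W_j}(\hat x))$. Applying \eqref{eq:taylor} to $\hat G_{j-1}\circ\varphi_{W_j}$, we get
\[
\frac{\tilde T-\hat T}{(\hat G_{j-1}\circ\varphi_{W_j})'(\tilde x)}=W_j^*f(\tilde x)-b+O(|b|^2).
\]
Since $\lambda_0^k\ge2^{-L}$, the left-hand side is $O(2^{-m-t_j+L})$. By \eqref{eq:b} and the definition of $m$, this is $O(2^{-2k}|b|)$. For large $n$ we conclude that
\begin{equation}\label{eq:cancel}
|W_j^*f(\tilde x)-b|<2^{-k}|b|.
\end{equation}
In particular $\|f\|_K\ge2^{-L-1}|b|\ge2^{-t_j-2L-2}$. In view of \eqref{eq:fsup},
\begin{equation}\label{eq:doubling}
f\ne0\quad\text{and}\quad\|f\|_\Omega\le2^m\|f\|_K.
\end{equation}

Condition \eqref{eq:doubling} is $\cF_{j-1}$-measurable. When it holds, Proposition \ref{prop:nonconc} bounds the conditional probability of \eqref{eq:cancel} by $O(m2^{-\kappa k})$. Therefore
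\[
\PP(\mathcal C_j)=O(m2^{-\kappa k})\cdot\PP\{\text{step }j\text{ is active}\}.
\]
Summing over $j$ completes the proof.
\end{proof}

\subsection{Entropy inside the window}

\begin{lem}\label{lem:entropy}
There is $c>0$, independent of $n$ and $s$, such that for large $n$ we have $\E H(\xi;s+m\,|\,s)\ge cn$.
\end{lem}

\begin{proof}
Put $I_j:=-\log\theta_j\{\tilde g_j\}$ and $I:=\sum_{j\le\tau}I_j$. Then $0\le I_j\le C_2n$, where $C_2:=\log(1/p_{\min})$, and
\[
\E(I_j\,|\,\cF_{j-1})=\sum_{v\in\Lambda^l}p_vH(\nu_n,\cP_{v,t_j+L}\,|\,\cP_{v,t_j})=e(t_j)-e(t_j+L).
\]
The intervals $[t_j,t_j+L]$, $j\le\tau$, cover $[t_*,s]$. So, by Lemma \ref{lem:hidden}, we always have
\[
\sum_{j\le\tau}\E(I_j\,|\,\cF_{j-1})\ge e(t_*)-e(s)\ge2\delta n.
\]
Let $\tau'$ be the first $j\le\tau$ with $I_1+\cdots+I_j>\delta n$, and let $\tau':=\tau$ if there is none. Writing $\rho:=\PP\{I>\delta n\}$,
\[
(1-\rho)2\delta n\le\E\sum_{j\le\tau'}\E(I_j\,|\,\cF_{j-1})=\E\sum_{j\le\tau'}I_j\le\delta n+\rho C_2n.
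\]
Thus $\rho\ge\rho_0:=\delta/(C_2+2\delta)$.

Let $\cR'$ be generated by $\cR$ and $(\tilde g_j)_{j\ge1}$. Given $\cR'$, the point $\hat T$ has law $\xi$, and the probability that $\hat g_j=\tilde g_j$ for all $j\le\tau$ is $2^{-I}$. Hence
\[
\xi\bigl(\cD_{s+m}(\tilde T)\bigr)\le2^{-I}+\PP(\mathcal C\,|\,\cR').
\]
By Lemma \ref{lem:collision}, \eqref{eq:params} and Markov's inequality, the last term is at most $2^{-\delta n}$ with probability $1-o(1)$. Consequently
\[
\E H(\xi,\cD_{s+m})=-\E\log\xi\bigl(\cD_{s+m}(\tilde T)\bigr)\ge(\rho_0-o(1))(\delta n-1).
\]
By Lemma \ref{lem:close}, $\xi$ is supported on $B(G_\tau(y),2^{-s})$, so $H(\xi;s)=O(1)$. The lemma follows with $c=\rho_0\delta/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nonlinear}]
Let $u$ be the prefix of $\omega$ in $\Psi_{t_{\tau+1}}$, and let $a:=G_\tau'(y)$. Both are $\cR$-measurable, and $|a|r_u\asymp2^{-s}$. Let $Z$ have law $\mu$ and be independent of everything else, and set $X:=\tilde G_\tau(\varphi_u(Z))$. By \eqref{eq:cut}, the point $\varphi_u(Z)$, like $y$, has law $\mu$ and is independent of $\bigvee_j\cF_j$. So \eqref{eq:stationary}, with $j=0$, shows that $X$ has law $\mu$.

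The points $y$ and $\varphi_u(Z)$ lie in $K$, at distance $O(r_u)=O(2^{-m})$ from each other. By Lemma \ref{lem:close} and Cauchy's estimate, the values of $\tilde G_\tau-G_\tau$ at these points differ by $O(2^{-s-m})$. Applying \eqref{eq:taylor} to $G_\tau$, we obtain
\[
X=(\tilde T-ay)+a\varphi_u(Z)+O(2^{-s-m}).
\]
The implicit constants do not depend on $n$ or $s$. Proposition \ref{prop:room}, with $T=\tilde T-ay$, therefore gives $\E H(\xi;s+m\,|\,s)=o(m)$ as $n\to\infty$. Since $m$ is a fixed multiple of $n$, this contradicts Lemma \ref{lem:entropy}.
\end{proof}

\section{Proof of the main results}\label{sec:main}

Let $\Phi$ be tame and satisfy \ref{M1}. Lemma \ref{lem:upper} gives $\alpha\le\min\{2,h/\chi\}$. Combining it with Corollary \ref{cor:linear} and Proposition \ref{prop:nonlinear}, we find that
\begin{equation}\label{eq:final}
\alpha=h/\chi\quad\text{whenever }\mu\text{ is non-saturated.}
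\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \ref{M4} and Proposition \ref{prop:tame}, which is proved independently below, $\Phi$ is tame. If $\alpha=2$, the upper bound is attained. If $\alpha<2$, then $\mu$ is non-saturated by Proposition \ref{prop:FR}, and \eqref{eq:final} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
If $\alpha<1$, then $\mu$ is non-saturated with $\gamma=1-\alpha$, and so $\alpha=h/\chi$. Hence $\alpha\ge\min\{1,h/\chi\}$ in all cases. For the last assertion, note that $\alpha\le1$ under either of its assumptions.
\end{proof}

\section{Proof of Proposition \ref{prop:tame} and Corollary \ref{cor:sets}}\label{sec:last}

Let $\Phi$ be any holomorphic IFS on $\Omega$, and let $\Omega_0$ be as in Section \ref{sec:prelim}. Fix $0<\rho<1$ such that $\Omega^{(3\rho)}\subset\Omega_0$ and $\Omega$ contains a closed disc $E$ of radius $\rho$. The following is a crude version of the classical growth estimates for multivalent functions.

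\begin{lem}\label{lem:valent}
Let $f$ be holomorphic on $\Omega_0$, and suppose that it takes each value at most $N$ times, counted with multiplicity. Then $\|f\|_\Omega\le2^{O(N^2)}\|f\|_E$.
\end{lem}

\begin{proof}
Write $f=Pf_1$, where $P$ is the monic polynomial with the same zeros as $f$. Then $\deg P\le N$, and $f_1$ has no zeros in $\Omega_0$. Put $r:=\rho/(4N)$, and let $w\in\Omega^{(2\rho)}$ be at distance greater than $r$ from the zeros of $f$. On $B(w,r)$ we may write $f=e^\phi$. By Bloch's theorem, the image of $\phi$ contains a disc of radius $cr|\phi'(w)|$, with $c>0$ absolute. This disc cannot contain $N+1$ points which are congruent modulo $2\pi i$. Thus $f'(w)/f(w)=O(N/r)$. Also $|P'(w)/P(w)|\le N/r$, and so $f_1'(w)/f_1(w)=O(N^2)$.

Each $z\in\Omega^{(\rho)}$ is the centre of a circle of radius at most $\rho$ consisting of such points $w$. By the maximum principle, $f_1'/f_1=O(N^2)$ on $\Omega^{(\rho)}$. Any two points of $\Omega$ are joined in $\Omega^{(\rho)}$ by a path of length $O(1)$, so $\log|f_1|$ oscillates by $O(N^2)$ on $\Omega$. Finally, $\|P\|_\Omega\le2^{O(N)}$, and $\|P\|_E\ge\rho^N$ because $P$ is monic.
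\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tame}]
Let $u,v\in\Lambda^n$ and $f:=\varphi_u-\varphi_v$. We may assume that $f$ is nonconstant, since \eqref{eq:tame} is trivial otherwise.

Suppose that $\|f\|_\Omega\ge2^{-C^n}$. We have $\|f\|_{\Omega_0}=O(1)$. Applying \eqref{eq:two} in the domain $\Omega_0$, to the compact set $\overline\Omega$ and the disc $E$, gives $\|f\|_E\ge2^{-O(C^n)}$. This settles the doubly exponentially separated case.

Now let $\Phi$ be algebraic, and let $d$ bound the degrees of the polynomials $P_i$. If $x:\Omega_0\to\Omega_0$ is holomorphic and nonconstant, then each of the functions $x$ and $\varphi_i\circ x$ has degree at most $d$ over the field generated over $\C$ by the other. The maps $\varphi_w$, with $w$ a suffix of $u$ or of $v$, form a chain of $2n$ such steps which leads from $\varphi_u$ through the identity to $\varphi_v$. So the field $\mathbb L$ that they generate has degree at most $d^{2n}$ over both $\C(\varphi_u)$ and $\C(\varphi_v)$. On the compact Riemann surface with function field $\mathbb L$, each of $\varphi_u$ and $\varphi_v$ therefore has at most $d^{2n}$ poles, and $f$ has degree at most $2d^{2n}$. Since the identity map belongs to $\mathbb L$, distinct points of $\Omega_0$ define distinct points of this surface, with the same orders of vanishing. Thus Lemma \ref{lem:valent} applies with $N=2d^{2n}$, and gives \eqref{eq:tame} for all $n$.
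\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sets}]
For $q\ge1$ let $\Phi_q:=\{\varphi_u\}_{u\in\Lambda^q}$. This system has attractor $K_\Phi$, satisfies \ref{M1}, and has no exact overlaps. It is also tame. Indeed, by \eqref{eq:lip} we have $|\varphi_{wu}-\varphi_{wv}|\asymp r_w|\varphi_u-\varphi_v|$ pointwise on $\Omega$. So \eqref{eq:tame} for words of length $n$ implies the same inequality, up to a constant factor, for words of length $q\lfloor n/q\rfloor$.

Give the word $u\in\Lambda^q$ a weight proportional to $r_u^{s(\Phi)}$. Let $\mu_q$, $h_q$ and $\chi_q$ be the resulting measure, entropy and Lyapunov exponent of $\Phi_q$. Since $\sum_{u\in\Lambda^q}r_u^{s(\Phi)}=2^{o(q)}$, bounded distortion gives $h_q=s(\Phi)\chi_q+o(q)$. As $\chi_q\asymp q$, it follows that $h_q/\chi_q\to s(\Phi)$.

Theorem \ref{thm:low} gives $\dim_HK_\Phi\ge\dim\mu_q\ge\min\{1,h_q/\chi_q\}$, which proves the assertion on the line. In the plane we use \cite[Lemmas 7.2 and 7.3]{FR}, whose proofs involve no separation. They state that if $\Phi$ satisfies \ref{M1}--\ref{M3}, then every $\Phi_q$ satisfies \ref{M2}, and at least one of $\Phi_q$ and $\Phi_{q+1}$ satisfies \ref{M3}. Theorem \ref{thm:main} thus gives $\dim_HK_\Phi\ge\min\{2,h_q/\chi_q\}$ for infinitely many $q$, and we let $q\to\infty$.
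\end{proof}

\end{document}
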